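\documentclass[12pt]{amsart}

\usepackage[letterpaper,total={6in,8.5in},top=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{topsep=4pt,itemsep=4pt,label=\alph*.}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\BV}{C^{1+\mathrm{BV}}}
\newcommand{\Cu}{C^\infty_u}
\newcommand{\Cs}{C^\infty_s}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Weak foliations and the coupled vortex equations]{Regularity of weak foliations and the coupled vortex equations}
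\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth transitive Anosov flows on closed $3$-manifolds whose weak bundles have derivatives of bounded variation. Up to finite covers and smooth orbit equivalence, they are the thermostats given by the coupled vortex equations for a quadratic or a cubic differential, and the flows contained in locally free actions of the affine group. This extends Ghys' classification and gives a dynamical characterization of convex projective surfaces. For dissipative flows we also show that the unstable multipliers alone determine the flow up to smooth orbit equivalence unless the weak stable bundle is smooth, and that the SRB measure of some smooth time change has maximal entropy if and only if one of the weak bundles is smooth.
\end{abstract}

\maketitle

\section{Introduction}

In 1993, Ghys classified the smooth Anosov flows on closed $3$-manifolds for which both weak bundles are smooth. By \cite[Th\'eor\`eme 4.6]{Gh93}, up to finite covers and smooth orbit equivalence, the only examples are suspensions of diffeomorphisms of the $2$-torus and the quasi-Fuchsian flows of \cite{Gh92}. The weak bundles are always $C^1$, and for volume preserving flows the obstruction to their smoothness was identified by Hurder and Katok \cite{HK}. Much less is known for \emph{dissipative} flows, that is, those preserving no volume form. We show that a slight weakening of Ghys' hypothesis still allows a complete classification, and that a second geometry, modelled on $\mathrm{SL}(3,\R)$, appears in it.

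The answer is best stated in terms of thermostats. Let $(M,g)$ be a closed oriented Riemannian surface of genus $\geq2$, and let $A$ be a differential of degree $m\geq2$ on $M$ such that
\begin{equation}\label{eq:vortex}
\bar\partial A=0,\qquad K_g=-1+(m-1)|A|_g^2 .
\end{equation}
These are the \emph{coupled vortex equations}. On the unit circle bundle of $g$, let $X_g$ and $V$ be the geodesic and vertical vector fields and put $\lambda(v)=\mathrm{Im}\,A(v,\dots,v)$. We call $X_g+\lambda V$ a \emph{vortex thermostat of degree $m$}. Mettler and Paternain \cite{MP} proved that it is Anosov, that it is dissipative unless $A=0$, and that for $m=3$ its orbits are the straight lines of a convex projective structure. Ceki\'c and Paternain \cite{CP} proved that the case $m=2$ gives exactly the quasi-Fuchsian flows.

We say that a $C^1$ bundle is of class $\BV$ if, in smooth charts, its second distributional derivatives are measures. We say that an Anosov vector field $X$ is \emph{affine} if, after a smooth time change, $[X,Z]=\pm Z$ for some smooth nowhere vanishing vector field $Z$. Then $X$ and $Z$ generate a locally free action of the affine group of the line. Such actions were classified by Ghys \cite{Gh85} and Asaoka \cite{As12}; they are the algebraic ones and Asaoka's non-homogeneous deformations.

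Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $X$ be a smooth transitive Anosov vector field on a closed $3$-manifold. Both weak bundles of $X$ are of class $\BV$ if and only if, up to finite covers, one of the following holds:
\begin{enumerate}
\item $X$ is smoothly orbit equivalent to a vortex thermostat of degree $2$.
\item $X$ is smoothly orbit equivalent to a vortex thermostat of degree $3$.
\item $X$ is affine.
\end{enumerate}
Moreover, if one of the weak bundles is of class $\BV$ without being smooth, then Item b or Item c holds.
\end{Theorem}

Nothing is assumed about the topology of the manifold. In Item b, the surface and its projective structure are recovered from the flow.

The same list governs a rigidity problem. For a closed orbit $\gamma$, let $e^{\ell^u(\gamma)}>1>e^{-\ell^s(\gamma)}$ be the moduli of the eigenvalues of its Poincar\'e map. For the quasi-Fuchsian flow of a pair of hyperbolic metrics $(g_1,g_2)$, the functions $\ell^u$ and $\ell^s$ are the marked length spectra of $g_1$ and $g_2$. One can therefore vary $\ell^s$ while keeping $\ell^u$ fixed, and one can exchange $\ell^u$ with $\ell^s$. Both operations turn out to be exceptional.

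\begin{Theorem}\label{thm:rigid}
Let $X$ be a smooth, transitive, dissipative Anosov vector field on a closed $3$-manifold, whose weak stable bundle is not smooth. Let $\Phi$ be an orbit equivalence from $X$ to a smooth Anosov vector field $Y$, and use it to identify closed orbits.
\begin{enumerate}
\item If $\ell^u_Y=\ell^u_X$, then $\ell^s_Y=\ell^s_X$, and $\Phi$ can be made a smooth diffeomorphism by sliding along orbits.
\item If $\ell^s_Y=\ell^u_X$, then $\ell^u_Y=\ell^s_X$. Up to finite covers, either $X$ is affine, or $X$ and $Y$ are smoothly orbit equivalent to the vortex thermostats of two dual convex projective structures.
\end{enumerate}
\end{Theorem}

Every dual pair does exchange $\ell^u$ and $\ell^s$, see \S\ref{ssec:cubic}. Item a removes half of the hypotheses in the classical theorem of de la Llave, Marco and Moriy\'on \cite{dlL}:

\begin{Corollary}\label{cor:torus}
A conjugacy between smooth Anosov diffeomorphisms of $\mathbb T^2$ that preserves the unstable Lyapunov exponents of periodic points is smooth, unless these exponents are all equal.
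\end{Corollary}

Our last result settles the entropy rigidity problem for dissipative flows.

\begin{Theorem}\label{thm:entropy}
A smooth, transitive, dissipative Anosov flow on a closed $3$-manifold has a smooth time change whose SRB measure is the measure of maximal entropy if and only if one of its weak bundles is smooth.
\end{Theorem}

By \cite[Section 4]{Gh93} and \cite{Ba95}, such a flow is topologically orbit equivalent, up to finite covers, to an algebraic one. For volume preserving flows the corresponding statement is Foulon's conjecture, recently proved by Gogolev \cite{Go} following the approach of De Simoi, Leguil, Vinhage and Yang \cite{DLVY}. The dissipative case was raised in \cite[Question 2]{DLVY}.

The closest earlier work is that of Gogolev, Leguil and Rodriguez Hertz \cite{GLRH}, which extends \cite{GRH}. They show that a \emph{time preserving} conjugacy is smooth unless it exchanges the SRB measures or some strong foliation is $C^1$, and that dissipative Anosov diffeomorphisms of $\mathbb T^2$ are determined by their full Jacobians at periodic points. Theorem \ref{thm:rigid} makes no assumption on periods. High regularity of the flow is essential: Cawley \cite{Ca} and Gu and Shi \cite{GS} showed that in the class $C^{1+\text{H\"older}}$ the functions $\ell^u$ and $\ell^s$ can be prescribed independently, and that entropy rigidity fails. We borrow from \cite{Ts,TZ,GLRH} the notion of a template, and from \cite{GRH,GLRH} the idea of reading multipliers off exponentially small terms attached to closed orbits.

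The argument runs as follows.
\begin{itemize}
\item The stable and unstable line bundles carry invariant continuous connections $\sigma^s$ and $\sigma^u$. Either the curvature $d\sigma^u$ determines both $\ell^u$ and $\ell^s$, or it is a linear combination of the two SRB measures $\mu^\pm$. The latter happens exactly when the weak stable bundle is $\BV$.
\item A function that is singular along unstable leaves, multiplied by one that is singular along stable leaves, has singularities that neither factor has. Such products must cancel. This gives a quadratic identity, Proposition \ref{prop:product}, which is the main new ingredient.
\item If neither weak bundle is smooth, the identity forces $d\sigma^u=2a\mu^+-b\mu^-$ and $d\sigma^s=-a\mu^++2b\mu^-$. Here one recognizes the Cartan matrix of $\mathfrak{sl}_3$. We integrate the corresponding flat connection and obtain a convex curve in $\mathbb{RP}^2$.
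\end{itemize}
We do not know whether transitivity can be dropped, or what finite regularity of $X$ would suffice.

Section \ref{sec:prelim} collects preliminaries and Section \ref{sec:templates} studies templates. Section \ref{sec:curvature} proves the dichotomy for the curvature. Section \ref{sec:product} contains the quadratic identity and the proof of Theorem \ref{thm:entropy}. The projective structure is built in Section \ref{sec:flat}, and Section \ref{sec:proofs} completes the remaining proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Anosov flows}\label{ssec:anosov}
Let $X$ be a smooth transitive Anosov vector field on a closed connected $3$-manifold $N$, with flow $\varphi_t$, strong bundles $E^u,E^s$ and weak bundles $E^{wu},E^{ws}$. Until Section \ref{sec:proofs} we assume that $E^u$ and $E^s$ are oriented, which can be arranged in a finite cover. Compact subsets of a leaf are understood in the leaf topology. A function or tensor is in $\Cu$ if its derivatives of all orders along the leaves $W^{wu}$ exist and are continuous on $N$. The class $\Cs$ is defined likewise. The words ``by symmetry'' refer to replacing $X$ by $-X$.

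We use the following known results; see \cite{FH} for general background.
\begin{itemize}
\item The weak bundles are $C^1$ \cite{Ha}, the bundles $E^u,E^{wu}$ are in $\Cu$, and all weak leaves are dense.
\item $\Cu\cap\Cs=C^\infty$ (Journ\'e's lemma \cite{Jo}).
\item A H\"older function whose integrals over closed orbits vanish equals $Xv$ with $v$ H\"older, and $v$ is smooth if the function is (Liv\v sic's theorem and \cite{LMM}).
\item An orbit equivalence can be slid along orbits so that it becomes H\"older, with a positive H\"older derivative along orbits. If it preserves both $\ell^u$ and $\ell^s$, it can be slid to a smooth diffeomorphism \cite{dlL,Po}, \cite[Appendix A]{GLRH}. We call this the \emph{periodic data theorem}.
\end{itemize}

\subsection{The connection forms}
For $h\in C^1(N)$ put $h_t=\int_0^th\circ\varphi_\tau\,d\tau$. There is a unique continuous $1$-form $\sigma_h$ with
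\begin{equation}\label{eq:sigma}
\sigma_h(X)=h,\qquad \varphi_t^*\sigma_h=\sigma_h+dh_t .
\end{equation}
It equals $-\lim_{t\to+\infty}dh_t$ on $E^s$ and $-\lim_{t\to-\infty}dh_t$ on $E^u$. If $h\in\Cu$, the second limit converges with all derivatives along unstable leaves, so that $\sigma_h|_{E^{wu}}\in\Cu$. The pull-back of $\sigma_h$ under $(t,z)\mapsto\varphi_tz$ is $\sigma_h+d(h_t(z))$, where $d$ now acts in both variables.

Fix a smooth metric, and let $\eta^u,\eta^s$ be unit $1$-forms with $\ker\eta^u=E^{ws}$ and $\ker\eta^s=E^{wu}$. Define $j^u,j^s,w$, and the sign of the volume form, by
\[
\mc L_X\eta^u=j^u\eta^u,\qquad \mc L_X\eta^s=-j^s\eta^s,\qquad \eta^u\wedge\eta^s=e^w\,\iota_X\vol .
\]
We choose the metric adapted to the flow, so that $j^u,j^s>0$. Differentiating $|\eta^u|^2=1$ along $X$ shows that $j^u$ is a smooth function of the point and of the plane $E^{ws}$, and similarly for $j^s$. Thus $j^u,j^s,w$ are $C^1$. The integrals of $j^u,j^s$ over closed orbits are $\ell^u,\ell^s$, and
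\begin{equation}\label{eq:div}
j^u-j^s=\dv X+Xw .
\end{equation}
Write $\lambda^u_t=e^{j^u_t}$, $\lambda^s_t=e^{-j^s_t}$, $\sigma^u=\sigma_{j^u}$ and $\sigma^s=\sigma_{j^s}$.

A combination $h=k_1j^u+k_2j^s$ with real coefficients is called \emph{admissible}, and $k=k_1+k_2$ is its \emph{weight}. We put
\[
h^+=h-k_1Xw,\qquad h^-=h+k_2Xw,\qquad \sigma_h^\pm=\sigma_{h^\pm}.
\]
By \eqref{eq:div}, $h^+-kj^s$ and $h^--kj^u$ are smooth. Hence
\[
\sigma_h^+|_{E^{wu}}\in\Cu,\qquad \sigma_h^-|_{E^{ws}}\in\Cs,\qquad \sigma_h=\sigma_h^++k_1dw=\sigma_h^--k_2dw .
\]

\subsection{Transversals}
A \emph{transversal} is a small smooth disc $\Sigma$ transverse to $X$, with coordinates $(x,y)$ in which $\iota_X\vol=dx\wedge dy$ and
\[
\eta^u=e^{w^-}(dx-q\,dy),\qquad \eta^s=e^{w^+}(dy-p\,dx),\qquad |p|,|q|<1 .
\]
Here $w^+$ is a smooth function of $(x,y,p)$, $w^-$ is a smooth function of $(x,y,q)$, and
\begin{equation}\label{eq:w}
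w=\log(1-pq)+w^++w^- .
\end{equation}
The weak foliations cut $\Sigma$ in \emph{unstable} and \emph{stable curves}, tangent respectively to
\[
U=\partial_x+p\,\partial_y,\qquad S=\partial_y+q\,\partial_x .
\]
There are $C^1$ \emph{product coordinates} $(\xi_1,\xi_2)$ whose coordinate fields $\partial_1,\partial_2$ are positive multiples of $U,S$. A \emph{rectangle} is a product of intervals in these coordinates. When we say that a function is $C^1$ along unstable curves, the derivative is meant to be continuous on $\Sigma$.

\begin{Lemma}\label{lem:basic}
We have $d\eta^u=\sigma^u\wedge\eta^u$ and $d\eta^s=-\sigma^s\wedge\eta^s$. On a transversal,
\begin{equation}\label{eq:slopes}
q_x=(\sigma^u-dw^-)(S),\qquad p_y=-(\sigma^s+dw^+)(U).
\end{equation}
The forms $dp,dw^+,dh^+$ are in $\Cu$, and $dq,dw^-,dh^-$ are in $\Cs$. The functions $Up$ and $Sq$ are $C^1$. The functions $Sp,Sw^\pm,Sw$ are $C^1$ along unstable curves.
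\end{Lemma}

\begin{proof}
By integrability, $d\eta^u=\beta\wedge\eta^u$ with $\beta$ continuous and $\beta(X)=j^u$. From $\varphi_t^*\eta^u=\lambda_t^u\eta^u$ we get $\varphi_t^*\beta=\beta+dj^u_t$ on $E^{ws}$, so $\beta=\sigma^u$ there. The case of $\eta^s$ is symmetric, and \eqref{eq:slopes} expresses the two identities in coordinates. It shows that $p_y\in\Cu$, hence $p_x=Up-pp_y\in\Cu$, and the claims about $dw^+,dh^+$ follow.

Write the unstable curves as $y=y(x,y_0)$. Then $\partial y/\partial y_0=\exp\int_0^xp_y$ has continuous $x$-derivatives of all orders, so $Up=\partial_x^2y$ is $C^1$. The statements about $q,w^-,h^-$ are symmetric. The last claim follows from $Sq\in C^1$ and $Sp=(1-pq)p_y+q\,Up$.
\end{proof}

\begin{Lemma}\label{lem:riccati}
The bundle $E^{ws}$ is smooth if and only if $\sigma^+_{j^u}\in\Cu$.
\end{Lemma}

\begin{proof}
Let $\tilde\sigma=\sigma^+_{j^u}+dw^+$. By \eqref{eq:w} and \eqref{eq:slopes}, $\tilde\sigma(S)=q_x-S\log(1-pq)$, that is,
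\[
Uq=(1-pq)\,\tilde\sigma(\partial_y+q\partial_x)-q\,(p_y+qp_x).
\]
If $\tilde\sigma\in\Cu$, this is an ODE for $q$ with coefficients in $\Cu$. Hence $q\in\Cu\cap\Cs$ is smooth. Conversely, if $q$ is smooth, the identity gives $\tilde\sigma(S)\in\Cu$, and we already know that $\tilde\sigma(U)\in\Cu$.
\end{proof}

\subsection{SRB measures}\label{ssec:srb}
The potentials $-j^u$ and $-j^s$ have zero pressure, and their equilibrium states $\mu^+$ and $\mu^-$ are the SRB measures of $X$ and $-X$ \cite{BR}. They are ergodic, have full support, and are limits of measures on closed orbits. We have $\mu^+=\mu^-$ if and only if $\ell^u=\ell^s$, if and only if $X$ preserves a smooth volume. If $X$ is dissipative, the variational principle gives
\begin{equation}\label{eq:production}
\int(j^u-j^s)\,d\mu^+<0<\int(j^u-j^s)\,d\mu^- .
\end{equation}
Put $\kappa(\gamma)=\ell^s(\gamma)/\ell^u(\gamma)$. We call $\gamma$ \emph{expanding} if $\kappa(\gamma)<1$ and \emph{contracting} if $\kappa(\gamma)>1$. By \eqref{eq:production}, a dissipative flow has closed orbits of both kinds.

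We also need the product structure of equilibrium states \cite{Hay,As08}. Curves transverse to $E^{wu}$ carry measures $\nu^+$, and curves transverse to $E^{ws}$ carry measures $\nu^-$, which are non-atomic and fully supported. Holonomy along a path $c$ in a weak unstable leaf multiplies $\nu^+$ by $\exp(-\int_c\sigma^u)$. Holonomy along a path $c$ in a weak stable leaf multiplies $\nu^-$ by $\exp(\int_c\sigma^s)$. We regard $\nu^+$ and $\nu^-$ as $1$-forms with measure coefficients, oriented like $\eta^s$ and $\eta^u$. Then
\begin{equation}\label{eq:nu}
d\nu^+=-\sigma^u\wedge\nu^+,\quad d\nu^-=\sigma^s\wedge\nu^-,\quad \iota_X\mu^+=\eta^u\wedge\nu^+,\quad \iota_X\mu^-=\nu^-\wedge\eta^s .
\end{equation}
On a transversal we simply write $\mu^\pm$ for the measures $\iota_X\mu^\pm$.

\subsection{Thermostats of degree three}\label{ssec:cubic}
A convex projective structure on $M$ is an identification $M=\rho(\pi_1M)\backslash\Omega$, where $\Omega\subset\mathbb{RP}^2$ is properly convex and $\rho$ takes values in $\mathrm{SL}(3,\R)$. By Labourie \cite{La} and Loftin \cite{Lo}, these structures correspond to the solutions of \eqref{eq:vortex} with $m=3$. By \cite{MP}, the orbit foliations of the vortex thermostats of degree $3$ are exactly the resulting foliations by oriented straight lines of the bundle $T_1M$ of tangent half-lines.

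The space of oriented chords of $\Omega$ is open in the dual sphere. Computing the action of $\rho(\gamma)$ there, with eigenvalues $\lambda_1>\lambda_2>\lambda_3>0$, gives
\begin{equation}\label{eq:roots}
\ell^u(\gamma)=\log(\lambda_1/\lambda_2),\qquad \ell^s(\gamma)=\log(\lambda_2/\lambda_3).
\end{equation}
The dual structure has holonomy $(\rho^{-1})^{T}$. The space of structures is connected, so, as in \cite[Section 5]{CP}, structural stability gives an orbit equivalence between the two thermostats that preserves free homotopy classes. By \eqref{eq:roots}, it exchanges $\ell^u$ and $\ell^s$.

\section{The templates $\theta_z$}\label{sec:templates}

For $z\in N$, parametrize the strong unstable leaf of $z$ as $c_z(r)$, with $c_z(0)=z$ and $dr=\exp(-\int_z\sigma^u)\,\eta^u$, the integral being taken along the leaf. Let $e$ be the unit vector field dual to $\eta^s$, and put
\[
e_z(r)=\exp\Big(-\int_z^{c_z(r)}\sigma^s\Big)\,e(c_z(r)),\qquad \nu_z(r)=\int_0^r\eta^s(e_z)\,\nu^- .
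\]
The restrictions to $E^{wu}$ of $e^{-w}\eta^u$, $\sigma^u-dw$ and $\sigma^s$ are in $\Cu$. Hence $c_z$ and $e_z$ are smooth, and depend continuously on $z$ in the $C^\infty$ topology. By \eqref{eq:sigma}, with $\lambda^{u}_t,\lambda^s_t$ evaluated at $z$,
\begin{gather}
\varphi_tc_z(r)=c_{\varphi_tz}(\lambda^u_tr),\qquad d\varphi_t\,e_z(r)=\lambda^s_t\,e_{\varphi_tz}(\lambda^u_tr)\mod E^{wu},\label{eq:equiv}\\
\nu_z(r)=\lambda^s_t\,\nu_{\varphi_tz}(\lambda^u_tr).\label{eq:nuz}
\end{gather}
In particular $r$ ranges over $\R$. The function $\nu_z(r)$ is jointly continuous and strictly increasing in $r$, so $|\nu_z(r)|\asymp\lambda^s_t$ whenever $\lambda^u_t|r|\asymp1$. Therefore
\begin{equation}\label{eq:gibbs}
\nu_z(\pm\infty)=\pm\infty,\qquad |\nu_z(r)|\asymp|r|^{\kappa(\gamma)}\ \text{ as $r\to0$, if }z\in W^{ws}(\gamma).
\end{equation}

Fix an admissible $h$ and consider $\theta_z(r)=\sigma_h^+(e_z(r))$. By \eqref{eq:sigma}, \eqref{eq:equiv} and Lemma \ref{lem:basic},
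\begin{equation}\label{eq:template}
\theta_z(r)=\lambda^s_t\,\theta_{\varphi_tz}(\lambda^u_tr)+K_{z,t}(r),
\end{equation}
where $K_{z,t}\in C^\infty(\R)$ depends continuously on $(z,t)$. Choose $n_0\geq2$ with $n_0j^u-j^s\geq1$. The identity $K_{z,t+t'}(r)=K_{z,t}(r)+\lambda^s_tK_{\varphi_tz,t'}(\lambda^u_tr)$ shows that $K_{z,t}^{(n_0)}$ converges in $C^\infty$ as $t\to-\infty$, uniformly in $z$. The limit solves the equation obtained by differentiating \eqref{eq:template} $n_0$ times. We subtract from $\theta_z$ an $n_0$-fold primitive of this limit, chosen continuously in $z$ with the same value at $0$, and keep the notation. From now on, then,
\[
\theta_z(0)=0,\qquad K_{z,t}\in\mc P:=\{\text{polynomials of degree $<n_0$ vanishing at }0\}.
\]
We call $\theta_z$ the \emph{template} of $h$. By symmetry, $\sigma_h^-$ defines a template $\bar\theta_z$ on stable leaves.

If $z'=c_z(r_0)$, there are constants $c,c'>0$ with
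\begin{equation}\label{eq:base}
\nu_{z'}(r)=c\,\big(\nu_z(r_0+c'r)-\nu_z(r_0)\big).
\end{equation}
The same formula holds for $\theta$ up to a smooth function. This function and the constants depend continuously on $(z,r_0)$.

\begin{Lemma}\label{lem:tau}
Let $\gamma$ be expanding. For $z\in W^{wu}(\gamma)$ we can write $\theta_z=\tau_z+\pi_z$, where $\pi_z\in\mc P$ is continuous in $z$ along the leaf, and $\tau_z$ obeys the rules \eqref{eq:nuz} and \eqref{eq:base}. Moreover, $\tau=0$ if and only if $\sigma_h^+\in\Cu$.
\end{Lemma}

\begin{proof}
For a point $z\in\gamma$ we have $\theta_z(r)=e^{-\ell^s}\theta_z(e^{\ell^u}r)+K(r)$. Since $\kappa(\gamma)$ is not an integer, this equation has a unique solution $\pi_z\in\mc P$. Put $\tau_z=\theta_z-\pi_z$, so that
\begin{equation}\label{eq:homog}
\tau_z(e^{\ell^u}r)=e^{\ell^s}\tau_z(r),
\end{equation}
and extend $\tau$ to the weak leaf by the two rules. Then $\pi_z=\theta_z-\tau_z$ is smooth, continuous in $z$ along the leaf, and solves \eqref{eq:template}. Differentiating $n_0$ times and letting $t\to-\infty$ gives $\pi_z\in\mc P$.

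If $\tau=0$, then $\theta_z\in\mc P$ for a dense set of $z$, hence for all $z$, with continuous coefficients. Together with \eqref{eq:sigma} this gives $\sigma_h^+\in\Cu$. Conversely, a smooth solution of \eqref{eq:homog} vanishes.
\end{proof}

\begin{Lemma}\label{lem:pointwise}
Let $\gamma$ be a closed orbit, $\kappa=\kappa(\gamma)$, and let $\mc K\subset W^{ws}(\gamma)$ be compact. As $r\to0$:
\begin{enumerate}
\item $\theta_z(r)=O(|r|^{\min(1,\kappa)-\eps})$ for every $\eps>0$, uniformly in $z\in\mc K$.
\item If $\kappa>1$, then $\theta_z(r)/r$ converges to a limit $\theta_z'(0)$, uniformly in $z\in\mc K$.
\item If $\kappa<1$ and $z$ is on the strong stable leaf of $z_*\in\gamma$, then $\theta_z(r)=c\,\tau_{z_*}(c'r)+o(|r|^\kappa)$ for some $c,c'>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $T$ be the period of $\gamma$, and put $z_i=\varphi_{iT}z$, $u_i=\lambda^u_{iT}(z)$, $s_i=\lambda^s_{iT}(z)$. Then $s_ie^{i\ell^s}\to c>0$ and $u_ie^{-i\ell^u}\to c'>0$, uniformly on $\mc K$. Iterating \eqref{eq:template},
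\[
\theta_z(r)=\sum_{0\leq i<I}s_iK_{z_i,T}(u_ir)+s_I\,\theta_{z_I}(u_Ir).
\]
While $u_I|r|$ is bounded, the $i$-th term of the sum is $O(s_iu_i|r|)$. If we choose $I$ with $u_I|r|\asymp1$, the last term is $O(|r|^\kappa)$. This proves Item a, and also Item b with $\theta_z'(0)=\sum_is_iu_iK_{z_i,T}'(0)$.

For Item c, fix a small $\delta>0$ and choose $I$ with $u_I|r|\asymp\delta$, so that $s_I\asymp(|r|/\delta)^\kappa$. The sum is $O(s_I\delta)$, and $\theta_{z_I}(u_Ir)=\tau_{z_*}(u_Ir)+O(\delta)+o(1)$. By \eqref{eq:homog},
\[
\limsup_{r\to0}|r|^{-\kappa}\,|\theta_z(r)-c\,\tau_{z_*}(c'r)|\leq C\delta^{1-\kappa},
\]
with $C$ independent of $\delta$. Now let $\delta\to0$.
\end{proof}

\begin{Lemma}\label{lem:bv}
The following are equivalent:
\begin{enumerate}
\item Some $\theta_z$ has bounded variation on some open interval.
\item There is $b\in\R$ such that $\theta_z-b\nu_z\in\mc P$ for all $z\in N$.
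\end{enumerate}
If $\gamma_+$ is expanding and $\gamma_-$ is contracting, they are also equivalent to:
\begin{enumerate}[resume]
\item For each compact $\mc K\subset W^{wu}(\gamma_+)$, the function $z\mapsto\theta_z'(0)$ is bounded on $\mc K\cap W^{ws}(\gamma_-)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Item b implies Item a, and by \eqref{eq:gibbs} it implies Item c.

Assume Item a. The points with dense forward orbit form a union of weak stable leaves of full $\mu^-$-measure, so they have full $\nu^-$-measure on every unstable arc. Differentiate the measure $d\theta$ with respect to $d\nu$ on the given arc. By the Lebesgue differentiation theorem and \eqref{eq:base}, we find a point $z$ with dense forward orbit, a number $b$ and a smooth function $G$ such that
\[
\sup_{|r|\leq\delta}|\theta_z-b\nu_z-G|=o\big(\nu_z(\delta)-\nu_z(-\delta)\big),\qquad \delta\to0 .
\]
Take $\delta=L/\lambda^u_t$ with $L$ fixed and $t\to+\infty$. The right hand side is $o(\lambda^s_t)$, and $G$ agrees with an element of $\mc P$ up to $O(\delta^{n_0})=o(\lambda^s_t)$. By \eqref{eq:nuz} and \eqref{eq:template}, the distance in $C^0[-L,L]$ from $\theta_{\varphi_tz}-b\nu_{\varphi_tz}$ to $\mc P$ tends to zero. The orbit of $z$ accumulates everywhere, so Item b follows by continuity.

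Assume Item c, and let $\tau_z,\pi_z$ be given by Lemma \ref{lem:tau} for $\gamma_+$. If $z\in W^{wu}(\gamma_+)\cap W^{ws}(\gamma_-)$, then
\[
\tau_z'(0)=\lambda^s_t\lambda^u_t\,\tau'_{\varphi_tz}(0)\longrightarrow0\qquad(t\to-\infty).
\]
Hence, for every $z\in W^{wu}(\gamma_+)$, we have $\pi_z'(r)=\theta_z'(r)$ whenever $c_z(r)\in W^{ws}(\gamma_-)$. By density and compactness, some compact subset of $W^{ws}(\gamma_-)$ meets $c_z(J)$ for every $z\in N$ and every interval $J\subset[0,1]$ of length $1/(2n_0)$. By Lemma \ref{lem:pointwise}, Item b, the polynomials $\pi_z'$ are therefore uniformly bounded at $n_0$ uniformly separated points. By Lagrange interpolation, $\pi_z$ stays in a bounded subset of $\mc P$ as $z$ ranges over the whole leaf $W^{wu}(\gamma_+)$. Thus $|\tau_z(1)|\leq C\nu_z(1)$ on this leaf. By \eqref{eq:nuz} and \eqref{eq:base}, every increment of $\tau_z$ is at most $C$ times the corresponding increment of $\nu_z$ in absolute value. This gives Item a.
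\end{proof}

\section{The curvature $\Delta_h$}\label{sec:curvature}

For $h$ admissible and $R$ a rectangle, put
\[
\Delta_h(R)=\int_{\partial R}\sigma_h=\int_{\partial R}\sigma_h^\pm .
\]
By \eqref{eq:sigma}, this does not change when $R$ is moved along the flow to another transversal. We say that $h$ is of \emph{SRB type}, with coefficients $(a,b)$, if
\[
\Delta_h(R)=a\mu^+(R)+b\mu^-(R)\quad\text{for all rectangles }R.
\]
In that case $d\sigma_h=a\,\iota_X\mu^++b\,\iota_X\mu^-$ as currents. The functions of SRB type form a vector space.

\subsection{The dichotomy}
We first relate $\Delta_h$ to the templates. Let $z'\in\Sigma$, and transfer $r$ and $e_{z'}(r)$ to the unstable curve of $z'$ by projecting along the flow. By Lemma \ref{lem:basic}, the functions $\eta^s(\partial_2)$ and $\eta^s(e_{z'})$ are both proportional to $\exp(-\int\sigma^s)$ on this curve. So $\partial_2$ is $C^1$ along the curve, and differs from a constant multiple of $e_{z'}$ by a $C^1$ multiple of $U$. Since $dh^+$ and $\sigma_h^+(U)$ are in $\Cu$, and $Sw$ is $C^1$ along unstable curves, we obtain
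\begin{equation}\label{eq:local}
\sigma_h(\partial_2)=\eta^s_{z'}(\partial_2)\,\theta_{z'}(r)+(\text{a $C^1$ function of }r).
\end{equation}
The last term depends continuously on $z'$ in the $C^1$ topology. The symmetric formula holds for $\sigma_h(\partial_1)$ along stable curves. For $R=[0,\xi_1]\times[0,\xi_2]$ we have
\begin{equation}\label{eq:stokes}
\Delta_h(R)=\int_0^{\xi_2}\big[\sigma_h(\partial_2)\big]_{(0,t)}^{(\xi_1,t)}dt-\int_0^{\xi_1}\big[\sigma_h(\partial_1)\big]_{(t,0)}^{(t,\xi_2)}dt .
\end{equation}

Suppose that the corner $z=(0,0)$ lies in $W^{wu}(\gamma)\cap W^{ws}(\delta)$, for two closed orbits $\gamma,\delta$. Then Lemma \ref{lem:pointwise}, Item a, gives
\begin{equation}\label{eq:upper}
|\Delta_h(R)|\leq C_\eps\big(|\xi_1|^{\min(1,\kappa(\delta))-\eps}|\xi_2|+|\xi_1|\,|\xi_2|^{\min(1,1/\kappa(\gamma))-\eps}\big).
\end{equation}
If $\gamma=\gamma_+$ is expanding and $\delta=\gamma_-$ is contracting, Item b shows that the limit
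\[
\mathfrak m_h(z)=\lim_{\xi_1,\xi_2\to0}\frac{\Delta_h(R)}{\int_R\eta^u\wedge\eta^s}
\]
exists on $\mc H:=W^{wu}(\gamma_+)\cap W^{ws}(\gamma_-)$, and that uniformly on $\mc H$
\begin{equation}\label{eq:melnikov}
\mathfrak m_h(z)=\theta_z'(0)-\bar\theta_z'(0)+O(1),\qquad \mathfrak m_h(z)=\lambda^u_t\lambda^s_t\,\mathfrak m_h(\varphi_tz).
\end{equation}

\begin{Proposition}\label{prop:dichotomy}
Let $X$ be dissipative, and fix any expanding $\gamma_+$ and contracting $\gamma_-$. The following are equivalent:
\begin{enumerate}
\item $h$ is of SRB type.
\item $\mathfrak m_h=0$ on $\mc H$.
\item $\theta$ satisfies the conditions of Lemma \ref{lem:bv}.
\item $\bar\theta$ satisfies the symmetric conditions.
\end{enumerate}
Moreover, $\sigma_h^+\in\Cu$ if and only if $h$ is of SRB type with $b=0$, and $\sigma_h^-\in\Cs$ if and only if $h$ is of SRB type with $a=0$.
\end{Proposition}

\begin{proof}
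At a point of $\mc H$ we have $\mu^\pm(R)=o(|\xi_1\xi_2|)$ by \eqref{eq:gibbs}, so Item a implies Item b.

The function $\bar\theta_z'(0)$ is bounded on compact subsets of $W^{wu}(\gamma_+)$. By \eqref{eq:melnikov}, Item c therefore says that $\mathfrak m_h$ is bounded on the intersection of $\mc H$ with each such subset. Letting $t\to-\infty$ in \eqref{eq:melnikov}, we see that this is equivalent to Item b. By symmetry, Items b and d are equivalent.

Assume Items c and d, and let $b$ be the constant of Lemma \ref{lem:bv}. By \eqref{eq:local}, along unstable curves
\begin{equation}\label{eq:variation}
d\big(\sigma_h(\partial_2)\big)=b\,\eta^s(\partial_2)\,\nu^-+(\text{a continuous function})\,d\xi_1 ,
\end{equation}
and similarly for $\sigma_h(\partial_1)$ along stable curves. By \eqref{eq:stokes} and \eqref{eq:nu},
\[
\Delta_h=a\mu^++b\mu^-+v\,\eta^u\wedge\eta^s
\]
for a constant $a$ and a continuous function $v$. Invariance under the flow makes $v$ a continuous function on $N$ with $v=\lambda^u_t\lambda^s_t\,v\circ\varphi_t$. So $v$ vanishes on the dense leaf $W^{wu}(\gamma_+)$, and Item a holds. The last assertion follows, because by \eqref{eq:gibbs} the functions $\nu_z$ are not smooth.
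\end{proof}

\begin{Corollary}\label{cor:bv}
If $X$ is dissipative, then $E^{ws}$ is $\BV$ if and only if $j^u$ is of SRB type. If $X$ preserves a volume and $E^{ws}$ is $\BV$, then $E^{ws}$ is smooth.
\end{Corollary}

\begin{proof}
Since $q_y=Sq-qq_x$ and $Sq\in C^1$, the bundle is $\BV$ if and only if $q_x$ has locally bounded variation on transversals. This can be tested in the $C^1$ product coordinates, where it means that the variations along coordinate lines are locally integrable. Now $q_x\in\Cs$. Along unstable curves, by \eqref{eq:slopes} and \eqref{eq:local}, $q_x$ is a positive $C^1$ multiple of the template of $j^u$, plus a $C^1$ function. Thus $E^{ws}$ is $\BV$ if and only if this template satisfies Lemma \ref{lem:bv}, which proves the first claim.

If $X$ preserves a volume, $\nu^-$ is a smooth multiple of $e^{-w}\eta^u$. Then $\nu_z$ is smooth, continuously in $z$. Lemma \ref{lem:bv} gives $\sigma^+_{j^u}\in\Cu$, and Lemma \ref{lem:riccati} applies.
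\end{proof}

\subsection{Comparing two flows}

\begin{Proposition}\label{prop:compare}
Let $X$ be dissipative and let $\Phi$ be an orbit equivalence from $X$ to a smooth Anosov vector field $Y$. Let $h$ and $h'$ be admissible for $X$ and $Y$, with the same integrals over corresponding closed orbits.
\begin{enumerate}
\item If $h$ is not of SRB type, then $\ell^u_Y=\ell^u_X$ and $\ell^s_Y=\ell^s_X$.
\item If $h$ is of SRB type with $b\neq0$, then $\ell^s_X=\ell^u_Y$ or $\ell^s_X=\ell^s_Y$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For a small rectangle $R$, let $R'$ be the projection of $\Phi(R)$ to a transversal of $Y$. We claim that
\begin{equation}\label{eq:topological}
|\Delta_h(R)|=|\Delta_{h'}(R')| .
\end{equation}
Let $c$ be a stable side of $R$, from $z_1$ to $z_2$. By \eqref{eq:sigma}, $\int_c\sigma_h=\lim\,(h_{t_1}(z_1)-h_{t_2}(z_2))$, where $t_1,t_2\to+\infty$ in such a way that $c$ flows to shorter and shorter paths between the points $\varphi_{t_i}z_i$. By the Liv\v sic theorem, there is a continuous $v$ such that the integral of $h'$ over the image of any orbit segment differs from that of $h$ by the increment of $v$. Hence $\int_{\Phi c}\sigma_{h'}=\int_c\sigma_h+v(z_2)-v(z_1)$. The left hand side makes sense because $\sigma_{h'}$ is closed on weak leaves. The same holds for unstable sides, and summing gives \eqref{eq:topological}.

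Let $R$ have a corner $z\in W^{wu}(\gamma)\cap W^{ws}(\delta)$. Apply to its unstable side $m$ times the contracting holonomy of the leaf $W^{ws}(\delta)$, and to its stable side $n$ times that of $W^{wu}(\gamma)$. We obtain rectangles $R_{m,n}$ with corner $z$ and sides
\[
|\xi_1|\asymp e^{-m\ell^u_X(\delta)},\qquad |\xi_2|\asymp e^{-n\ell^s_X(\gamma)} .
\]
This construction commutes with $\Phi$. Writing $\ell_Y^{\min}=\min(\ell^u_Y,\ell^s_Y)$, we deduce from \eqref{eq:topological} and from \eqref{eq:upper} for $Y$ that
\begin{equation}\label{eq:upperY}
|\Delta_h(R_{m,n})|\leq C_\eps e^{\eps(m+n)}\big(e^{-m\ell_Y^{\min}(\delta)-n\ell^s_Y(\gamma)}+e^{-m\ell^u_Y(\delta)-n\ell_Y^{\min}(\gamma)}\big).
\end{equation}

Next we observe that
\begin{equation}\label{eq:pressure}
\ell^s_X\geq\ell_Y^{\min}\text{ on all expanding orbits of $X$}\quad\Longrightarrow\quad \ell^s_X\in\{\ell^u_Y,\ell^s_Y\}.
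\end{equation}
Indeed, $\ell^u_Y$ and $\ell^s_Y$ are the integrals over closed $X$-orbits of H\"older functions $f_1,f_2$, and $-f_i$ has zero pressure by Abramov's formula. By \eqref{eq:production}, $\mu^-$ is a limit of expanding orbits. Hence its entropy $\int j^sd\mu^-$ is at least $\int f_i\,d\mu^-$ for some $i$. Thus $\mu^-$ is the equilibrium state of $-f_i$, and $f_i$ is cohomologous to $j^s$.

For Item b, let $z$ lie on an expanding orbit $\gamma=\delta$. By \eqref{eq:gibbs}, $\mu^-(R_{n,n})\asymp e^{-2n\ell^s_X(\gamma)}$ and $\mu^+(R_{n,n})\asymp e^{-2n\ell^u_X(\gamma)}$. Since $b\neq0$, we get $|\Delta_h(R_{n,n})|\asymp e^{-2n\ell^s_X(\gamma)}$ for large $n$. Now \eqref{eq:upperY} gives $\ell^s_X(\gamma)\geq\ell_Y^{\min}(\gamma)$, and \eqref{eq:pressure} applies.

For Item a, take any expanding $\gamma_+$ and any contracting $\gamma_-$. By Proposition \ref{prop:dichotomy}, there is $z\in\mc H$ with $\mathfrak m_h(z)\neq0$. For all large $m,n$ we then have
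\[
|\Delta_h(R_{m,n})|\asymp e^{-m\ell^u_X(\gamma_-)-n\ell^s_X(\gamma_+)} .
\]
Fixing $m$ and letting $n\to\infty$ in \eqref{eq:upperY} gives $\ell^s_X(\gamma_+)\geq\ell_Y^{\min}(\gamma_+)$. So $\ell^s_X\in\{\ell^u_Y,\ell^s_Y\}$, and by symmetry the same is true of $\ell^u_X$. As $\ell^u_X\neq\ell^s_X$, it remains to exclude the case $\ell^u_Y=\ell^s_X$, $\ell^s_Y=\ell^u_X$. In that case, for $m=n$, the two terms in \eqref{eq:upperY} decay at the rates $\ell^u_X(\gamma_-)+\ell^u_X(\gamma_+)$ and $\ell^s_X(\gamma_-)+\ell^s_X(\gamma_+)$. Both exceed $\ell^u_X(\gamma_-)+\ell^s_X(\gamma_+)$, a contradiction.
\end{proof}

\section{The quadratic identity and proof of Theorem \ref{thm:entropy}}\label{sec:product}

In this section $X$ is dissipative. Fix an expanding $\gamma_+$, a contracting $\gamma_-$, and a point of $W^{ws}(\gamma_+)\cap W^{wu}(\gamma_-)$. Its orbit runs in the direction opposite to those in $\mc H$, so both templates may be singular there. Take a transversal with coordinates $z=(x,y)$ centred at this point, whose axes are its unstable and stable curves. Then $p(x,0)=q(0,y)=0$. Put
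\[
\kappa=\kappa(\gamma_+)\in(0,1),\qquad \kappa'=1/\kappa(\gamma_-)\in(0,1).
\]

\subsection{Profiles}
For $h$ admissible of weight $k$, define
\[
f_h=(\sigma_h^++k\,dw^+)(U)\in\Cu,\qquad g_h=(\sigma_h^--k\,dw^-)(S)\in\Cs .
\]
By \eqref{eq:slopes}, $g_{j^u}=q_x$ and $f_{j^s}=-p_y$. Let $\Lambda=e^{\ell^u(\gamma_+)}$ and $\Lambda'=e^{\ell^s(\gamma_-)}$.

\begin{Lemma}\label{lem:profiles}
There are continuous functions $P_h,Q_h$ on $\R$, depending linearly on $h$, with $P_h(\Lambda x)=\Lambda^\kappa P_h(x)$ and $Q_h(\Lambda'y)=\Lambda'^{\kappa'}Q_h(y)$, such that
\[
g_h(z)=g_h(0)+P_h(x)+o(|z|^\kappa),\qquad f_h(z)=f_h(0)+Q_h(y)+o(|z|^{\kappa'}).
\]
Moreover, $P_h=0$ if and only if $\sigma_h^+\in\Cu$, and $Q_h=0$ if and only if $\sigma_h^-\in\Cs$.
\end{Lemma}

\begin{proof}
By \eqref{eq:local} and Lemma \ref{lem:basic}, on the $x$-axis $g_h$ is a positive $C^1$ multiple of the template, plus a $C^1$ function. Lemma \ref{lem:pointwise}, Item c, gives the expansion on the axis, with $P_h$ a rescaling of $\tau_{z_*}$. The criterion for $P_h=0$ is Lemma \ref{lem:tau}.

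The stable curve through $z$ meets the axis at $x'=x+O(|z|^2)$, and $g_h(z)=g_h(x',0)+O(|z|)$. The functions $\eps^{-\kappa}P_h(\eps\,\cdot)$ are locally equicontinuous, so $P_h(x')=P_h(x)+o(|z|^\kappa)$. This gives the expansion in two variables. It determines $P_h$, whence linearity. The case of $f_h$ is symmetric.
\end{proof}

We write $P_u,Q_u,P_s,Q_s$ for the profiles of $j^u$ and $j^s$. By Lemma \ref{lem:riccati},
\begin{equation}\label{eq:smooth}
E^{ws}\text{ is smooth}\iff P_u=0,\qquad E^{wu}\text{ is smooth}\iff Q_s=0 .
\end{equation}
Let $p_0,q_0$ be the linear parts of $p,q$ at $0$, and put $\hat P(x)=\int_0^xP_u$, $\hat Q(y)=\int_0^yQ_s$. Integrating from the axes, we get
\begin{equation}\label{eq:pq}
\dot q:=q-q_0=\hat P(x)+o(|z|^{1+\kappa}),\qquad \dot p:=p-p_0=-\hat Q(y)+o(|z|^{1+\kappa'}).
\end{equation}

\subsection{Negligible distributions}
For $\chi\in C_c^\infty(\R^2)$ write $\chi_\eps(z)=\chi(z/\eps)$. Call a distribution $T$ near $0$ \emph{negligible} if for every $L$ there is $n$ such that
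\[
\langle T,(\partial_x^n\partial_y^n\chi)_\eps\rangle=O(\eps^L)\quad\text{as $\eps\to0$, for every }\chi .
\]
Negligible distributions form a vector space, stable under $\partial_x$ and $\partial_y$. We write $\equiv$ for equality modulo this space. The next lemma is a pointwise form of the familiar wavefront set bounds for leafwise smooth functions and SRB measures, see for instance \cite{CP22}.

\begin{Lemma}\label{lem:negligible}
Functions in $\Cu$ or $\Cs$, and the measures $\mu^\pm$, are negligible.
\end{Lemma}

\begin{proof}
Let $\mu$ be $dx\,dy$ or $\mu^+$. There is $\varrho\in\Cu$ such that $\int(Uv+\varrho v)\,d\mu=0$ for all compactly supported $v\in\Cu$. Indeed, $\varrho$ is the logarithmic derivative of the density of $\mu$ along unstable curves. It equals $p_y$ in the first case and, by \eqref{eq:nu} and \eqref{eq:w}, $-f_{j^u}$ in the second. Since $(\partial_x\chi)_\eps=\eps\,U(\chi_\eps)-p\,(\partial_y\chi)_\eps$, for all $v\in\Cu$ we have
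\[
\int v\,(\partial_x\chi)_\eps\,d\mu=-\eps\int(Uv+\varrho v)\chi_\eps\,d\mu-\int pv\,(\partial_y\chi)_\eps\,d\mu .
\]
Apply this $n$ times to $\int v\,(\partial_x^n\chi)_\eps\,d\mu$. A term in which the first alternative is taken $i$ times carries a factor $\eps^i$, and its coefficient is divisible in $\Cu$ by $p^{\max(n-2i,0)}$. As $p=O(\eps)$ on the support, every term is $O(\eps^{n/2})$. The cases of $\Cs$ and $\mu^-$ are symmetric.
\end{proof}

Let $\Psi(p,q)$ be smooth near $(0,0)$. Then $\Psi(p,q_0)\in\Cu$ and $\Psi(p_0,q)\in\Cs$. Taking the mixed difference of $\Psi$, we find
\begin{equation}\label{eq:mixed}
\Psi(p,q)\equiv\big(\partial_p\partial_q\Psi(0)+o(1)\big)\,\dot p\,\dot q .
\end{equation}
If $v\in\Cu$ and $\dot v=v-v(0)$, then $\Psi(p,q_0)\dot v\in\Cu$, and so
\begin{equation}\label{eq:mixed2}
\Psi(p,q)\,v\equiv\big(\partial_q\Psi(0)+o(1)\big)\,\dot q\,\dot v+O(|\dot p\,\dot q|).
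\end{equation}
For $v\in\Cs$ the same holds with $p$ and $q$ exchanged.

Finally, fix a sequence $\eps_i\to0$ such that $\log\eps_i\to0$ both modulo $\log\Lambda$ and modulo $\log\Lambda'$. It exists by recurrence of linear flows on tori. Then $\eps_i^{-\kappa}P_h(\eps_ix)\to P_h(x)$ locally uniformly. The same is true of $Q_h,\hat P,\hat Q$ with their respective degrees.

\begin{Proposition}\label{prop:product}
If $h$ is of SRB type and has weight $k$, then for all $x,y$
\[
P_u(x)Q_h(y)+P_h(x)Q_s(y)+k\,P_u(x)Q_s(y)=0 .
\]
\end{Proposition}

\begin{proof}
Write $\tilde\sigma=\sigma_h^++k\,dw^+=\sigma_1dx+\sigma_2dy$. Then $d\tilde\sigma=a\mu^++b\mu^-$ is negligible. We have $\tilde\sigma(U)=f_h$ and, by \eqref{eq:w},
\[
\tilde g:=\tilde\sigma(S)=g_h-kS\log(1-pq)=g_h+kq\,p_y+k\,\frac{p\,Sq+q^2\,Up}{1-pq}.
\]
Therefore
\[
\sigma_1=\frac{f_h-p\tilde g}{1-pq},\qquad \sigma_2=\frac{\tilde g-qf_h}{1-pq}.
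\]
Both are sums of terms $\Psi(p,q)v$, where $v$ is one of $f_h,p_y,Up\in\Cu$ or one of $g_h,Sq\in\Cs$. Apply \eqref{eq:mixed2} to each term, and put $d=1+\kappa+\kappa'$. The error $O(|\dot p\dot q|)$ is $o(|z|^d)$. So are the contributions of $Up$ and $Sq$, because these functions are $C^1$ and $\kappa,\kappa'<1$. Among the other terms, the relevant derivative of $\Psi$ at $0$ vanishes except for $-pg_h/(1-pq)$ in $\sigma_1$, and $q(kp_y-f_h)/(1-pq)$ in $\sigma_2$. By Lemma \ref{lem:profiles} and \eqref{eq:pq},
\[
\sigma_1\equiv P_h(x)\hat Q(y)+o(|z|^d),\qquad \sigma_2\equiv-\hat P(x)\,(kQ_s+Q_h)(y)+o(|z|^d).
\]
Now pair $\partial_x\sigma_2-\partial_y\sigma_1\equiv0$ with $(\partial_x^n\partial_y^n\chi)_{\eps_i}$ for large $n$, divide by $\eps_i^{1+d}$, and let $i\to\infty$. We obtain
\[
\partial_x^n\partial_y^n\big(P_u\otimes(kQ_s+Q_h)+P_h\otimes Q_s\big)=0 .
\]
No non-zero polynomial satisfies the homogeneity relations of Lemma \ref{lem:profiles}. So $\partial_x^n$ and $\partial_y^n$ are injective on the two spaces of profiles, and their tensor product is injective as well.
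\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy}}
The SRB measure of a time change $X/h_0$ has maximal entropy if and only if $\ell^u(\gamma)$ is a constant multiple of $\int_\gamma h_0$. If one of the weak bundles is smooth, then $j^u$ or $j^s+\dv X$ is a smooth function with integrals $\ell^u$. Averaging it along the flow makes it positive and gives the desired time change. (These functions are defined even when the bundles are not orientable.)

Conversely, suppose that a smooth $h_0$ has integrals $\ell^u$, and pass to a cover where the bundles are oriented. By the Liv\v sic theorem,
\[
j^u-h_0=Xv^-,\qquad j^s+\dv X-h_0=Xv^+ ,
\]
with $v^\pm$ continuous. Along weak stable leaves $v^-$ is a primitive of $\sigma_{j^u-h_0}$, so $v^-\in\Cs$. Likewise $v^+\in\Cu$. By \eqref{eq:div} and transitivity, $w-v^-+v^+$ is constant. Then \eqref{eq:w} shows that $\log(1-pq)$ is negligible. On the other hand, \eqref{eq:mixed} and \eqref{eq:pq} give
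\[
\log(1-pq)\equiv\hat P(x)\hat Q(y)+o(|z|^{2+\kappa+\kappa'}).
\]
Rescaling along $\eps_i$ as above, we find $\partial_x^n\partial_y^n(\hat P\otimes\hat Q)=0$ for large $n$. Hence $P_u=0$ or $Q_s=0$, and \eqref{eq:smooth} concludes the proof. \qed

\section{The flat connection $\Theta$}\label{sec:flat}

This section is devoted to the following statement.

\begin{Proposition}\label{prop:convex}
Let $X$ be dissipative. Suppose that $\frac13(2j^u+j^s)$ and $\frac13(j^u+2j^s)$ are of SRB type, with coefficients $(a,0)$ and $(0,b)$ where $ab\neq0$. Then, up to finite covers, $X$ is smoothly orbit equivalent to a vortex thermostat of degree $3$.
\end{Proposition}

\subsection{The structure equations}
Put
\[
\beta_1=\tfrac13(2\sigma^u+\sigma^s),\qquad \beta_3=-\tfrac13(\sigma^u+2\sigma^s),\qquad \beta_2=-\beta_1-\beta_3 .
\]
Then $\beta_1-\beta_2=\sigma^u$, $\beta_2-\beta_3=\sigma^s$, $d\beta_1=a\,\iota_X\mu^+$ and $d\beta_3=-b\,\iota_X\mu^-$. These forms are continuous and their differentials are measures. Smoothing one of them with the heat operator justifies $\int\beta_3\wedge d\beta_1=\int\beta_1\wedge d\beta_3$, that is,
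\[
a\int(j^u+2j^s)\,d\mu^+=b\int(2j^u+j^s)\,d\mu^- .
\]
So $ab>0$. Replacing $\eta^u$ by $-\eta^u$ reverses the orientation and changes the signs of $a$ and $b$, so we may assume $a,b>0$. Define
\[
\Theta=\begin{pmatrix}\beta_1&a\nu^+&0\\ \eta^u&\beta_2&\eta^s\\ 0&b\nu^-&\beta_3\end{pmatrix}.
\]
We have $d\Theta+\Theta\wedge\Theta=0$, in the sense of integrals over rectangles. The diagonal entries of this equation are the hypothesis. The four adjacent entries are Lemma \ref{lem:basic} and \eqref{eq:nu}. The corner entries say that $\nu^+\wedge\eta^s=\nu^-\wedge\eta^u=0$.

Let $\widetilde N$ be the universal cover of $N$, and $\Gamma=\pi_1N$.

\begin{Lemma}\label{lem:frame}
There are a homomorphism $\rho:\Gamma\to\mathrm{SL}(3,\R)$ and a continuous map $\mc F:\widetilde N\to\mathrm{SL}(3,\R)$ with $\mc F(\gamma z)=\rho(\gamma)\mc F(z)$, such that $d\mc F=\mc F\Theta$ along orbits and along strong stable and unstable leaves.
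\end{Lemma}

\begin{proof}
On a transversal, replace the product coordinates by
\[
x_1=\xi_1+\int_0^{\xi_1}\nu^-,\qquad x_2=\xi_2+\int_0^{\xi_2}\nu^+ ,
\]
with the integrals taken along the axes. Along coordinate lines, $\Theta=B_1dx_1+B_2dx_2$ with $B_1,B_2$ bounded and Borel. Moreover, $B_1$ is uniformly Lipschitz in $x_2$, and $B_2$ is uniformly Lipschitz in $x_1$. For the diagonal entries this is \eqref{eq:variation}; for the others it follows from the holonomy rules.

Consider a rectangle $R$ with sides at most $\eps$ in these coordinates, and expand the transport around $\partial R$ in iterated integrals. In the quadratic terms we may freeze $x_2$ in $B_1$ and $x_1$ in $B_2$, at the cost of an error $O(\eps^3)$. For frozen coefficients the transport is a group commutator. Hence the transport equals
\[
\mathrm{id}+\int_{\partial R}\Theta+\int_R[B_1,B_2]\,dx_1dx_2+O(\eps^3)=\mathrm{id}+O(\eps^3).
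\]
Divide an arbitrary rectangle into $n^2$ equal ones. Its transport is a product of $n^2$ bounded conjugates of matrices $\mathrm{id}+O(n^{-3})$, so it is trivial. Thus $d\mc F=\mc F\Theta$ has a continuous solution on the transversal.

Extend this solution to a flow box by $\mc F(\varphi_tz)=\mc F(z)D$, where $D$ is diagonal with entries $\exp\int_0^t\beta_i(X)$. The equation still holds, since by \eqref{eq:sigma} the pull-back of $\Theta$ under $(t,z)\mapsto\varphi_tz$ is $D^{-1}\Theta D+D^{-1}dD$. Local solutions are unique up to a constant left factor, so they continue to $\widetilde N$ and define $\rho$.
\end{proof}

Let $\e_1,\e_2,\e_3$ be the columns of $\mc F$. The point $[\e_1]\in\mathbb{RP}^2$ is constant on weak stable leaves, and $[\e_3]$ is constant on weak unstable leaves. Along the strong unstable leaf of $z$ the system is triangular. Solving it gives
\begin{equation}\label{eq:curve}
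[\e_1(c_z(r))]=[\e_1(z)+r\,\e_2(z)+\phi(r)\,\e_3(z)],\qquad \phi(r)=b\int_0^r\nu_z(t)\,dt .
\end{equation}
The function $\phi\geq0$ is strictly convex, and superlinear by \eqref{eq:gibbs}. So the curve \eqref{eq:curve} tends to $[\e_3(z)]$ at both ends, and together with this point it bounds a strictly convex domain $\Omega_z$. Symmetrically, along the strong stable leaf of $z$, with parameter $r'$,
\begin{equation}\label{eq:curve2}
[\e_3]=[\e_3(z)+r'\,\e_2(z)+\psi(r')\,\e_1(z)],\qquad \psi\geq0,\quad\psi(0)=0 .
\end{equation}
Comparing signs, we see that \emph{the points \eqref{eq:curve} and \eqref{eq:curve2} are distinct whenever $rr'\leq0$.}

\subsection{The orbit space}
We use the following results of Barbot \cite{Ba95} and Fenley \cite{Fe}. The orbit space $\mc O$ of the lifted flow is a plane with two transverse foliations by lines, and a stable and an unstable leaf meet at most once. If the space of stable leaves is Hausdorff, then either every stable leaf meets every unstable leaf, or $\mc O$ is the strip $\{(s,t):t<s<t+1\}$, with stable leaves $s=\mathrm{const}$ and unstable leaves $t=\mathrm{const}$. The use of positivity in the next proof is in the spirit of Barbot's argument for contact flows \cite{Ba01}.

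\begin{Lemma}\label{lem:domain}
The domain $\Omega_z$ does not depend on $z$.
\end{Lemma}

\begin{proof}
Fix $z$. Let $\mc S_r\subset\mc O$ be the stable leaf through $c_z(r)$, and let $\mc U_{r'}$ be the unstable leaf through the point of parameter $r'$ on the stable leaf of $z$. We claim that
\begin{equation}\label{eq:complete}
\mc S_r\cap\mc U_{r'}\neq\emptyset\quad\text{whenever }rr'\leq0 .
\end{equation}
The two cases are alike, so fix $r_0'<0$. The set of $r$ for which $\mc S_r$ meets all the $\mc U_{r'}$, $r'\in[r_0',0]$, is open and contains $0$. Suppose that there is a first $r_*>0$ outside this set. As $r\uparrow r_*$, the point $\mc S_r\cap\mc U_{r'}$ moves monotonically along $\mc U_{r'}$. If it escaped to infinity, then \eqref{eq:curve}, applied to the leaf $\mc U_{r'}$, would give $[\e_1](\mc S_{r_*})=[\e_3](\mc U_{r'})$. We have just seen that this is impossible, so the point converges. By the local product structure, the stable leaf of the limit is locally constant in $r'$. It therefore equals $\mc S_{r_*}$ for all $r'\in[r'_0,0]$. This contradiction proves \eqref{eq:complete}.

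Suppose now that a monotone sequence of stable leaves $\mc S^n$ converges to both $\mc S$ and $\mc S'$. Take unstable leaves $\mc U,\mc U'$ crossing $\mc S,\mc S'$ respectively. Both cross $\mc S^n$ for large $n$. By \eqref{eq:complete}, applied at one of the two points $\mc U\cap\mc S^n$ and $\mc U'\cap\mc S^n$, either $\mc S$ meets $\mc U'$ or $\mc S'$ meets $\mc U$. A single unstable leaf then crosses both limits, so $\mc S=\mc S'$. Thus the space of stable leaves is Hausdorff.

If every stable leaf met every unstable leaf, all the curves \eqref{eq:curve} would have the same endpoint. Then $[\e_3]$ would be constant, contrary to \eqref{eq:curve2}. So $\mc O$ is a strip, and $[\e_1]$ is a continuous function of $s\in\R$. On the unstable leaf $t=\mathrm{const}$, formula \eqref{eq:curve} gives $[\e_1](t)=[\e_1](t+1)$ and $\partial\Omega_z=[\e_1]([t,t+1])$. Hence $[\e_1]$ is periodic, and $\partial\Omega_z=[\e_1](\R)$ for all $z$.
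\end{proof}

\subsection{Proof of Proposition \ref{prop:convex}}
The domain $\Omega=\Omega_z$ is invariant under $\rho(\Gamma)$. Its group of projective automorphisms is discrete. Indeed, this group is closed, and a non-trivial one-parameter subgroup would move some point of $\partial\Omega$ along a smooth arc. But $\phi'=b\nu_z$ fails to be Lipschitz at a dense set of points, by \eqref{eq:gibbs}.

So $\rho(\Gamma)$ acts properly discontinuously on $\Omega$. By Selberg's lemma, after passing to a finite cover of $N$ we may assume that it acts freely and preserves orientation. Let $M=\rho(\Gamma)\backslash\Omega$.

Send $z\in\widetilde N$ to the point $[\e_1(z)+\e_3(z)]$, which lies in $\Omega$ by \eqref{eq:curve}, together with the direction of the chord from $[\e_3(z)]$ to $[\e_1(z)]$. Since $(\beta_1-\beta_3)(X)=j^u+j^s>0$, each orbit is mapped homeomorphically onto its oriented chord. By \eqref{eq:curve} and \eqref{eq:curve2}, nearby orbits have different chords. By invariance of domain, we obtain an equivariant local homeomorphism $\widetilde N\to T_1\Omega$. It descends to a finite covering $N\to T_1M$, because $N$ is compact. In particular $M$ is closed. It has genus $\geq2$, since $\Gamma$ has exponential growth.

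By \S\ref{ssec:cubic}, $X$ is thus orbit equivalent to a finite cover of a vortex thermostat of degree $3$. For a closed orbit $\gamma$, the eigenvalues of $\rho(\gamma)$ are $\exp\int_\gamma\beta_i$. By \eqref{eq:roots}, the orbit equivalence preserves $\ell^u$ and $\ell^s$, and the periodic data theorem makes it smooth. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rigid}}\label{sec:proofs}

Regularity of the weak bundles, dissipativity and identities between multipliers are unaffected by finite covers. We may therefore use the previous sections freely.

\begin{Proposition}\label{prop:final}
Let $X$ be dissipative. If $j^u$ is of SRB type and $E^{ws}$ is not smooth, then Item b or Item c of Theorem \ref{thm:main} holds.
\end{Proposition}

\begin{proof}
By \eqref{eq:smooth}, $P_u\neq0$. Proposition \ref{prop:product} for $h=j^u$ reads $P_u\otimes(Q_u+2Q_s)=0$, so
\[
Q_u+2Q_s=0 .
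\]
By Lemma \ref{lem:profiles} and Proposition \ref{prop:dichotomy}, $j^u+2j^s$ is of SRB type with first coefficient zero. Hence $j^s$ is of SRB type too, and Proposition \ref{prop:product} for $h=j^s$ gives
\[
(2P_u+P_s)\otimes Q_s=0 .
\]

Suppose that $Q_s\neq0$. Then $2P_u+P_s=0$, so $2j^u+j^s$ is of SRB type with second coefficient zero. The two remaining coefficients are non-zero, because $2Q_u+Q_s=-3Q_s$ and $P_u+2P_s=-3P_u$. Proposition \ref{prop:convex} gives Item b.

Suppose that $Q_s=0$. Then $E^{wu}$ is smooth, so $dw\in\Cs$. Also $Q_u=0$, so $\sigma^u\in\Cs$. Let $h_0>0$ be an average along the flow of the smooth function $j^s+\dv X$. The form $\sigma_{h_0}$ differs from $\sigma^u-dw$ by a smooth form, so it is in $\Cs$. Its restriction to $E^{wu}$ is also in $\Cu$, hence smooth. The kernel of this restriction is a smooth line bundle. It is invariant under the flow of $X/h_0$, which preserves $\sigma_{h_0}$, so it is the strong unstable bundle of that flow. The periods of $X/h_0$ equal $\ell^u$. By the smooth Liv\v sic theorem, the line bundle has a nowhere vanishing smooth section $Z$ with $[X/h_0,Z]=-Z$. This is Item c.
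\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that one weak bundle is $\BV$ but not smooth. Items b and c are invariant under time reversal (for Item b, use the flip of $T_1M$), so we may assume that this bundle is $E^{ws}$. By Corollary \ref{cor:bv}, $X$ is dissipative and $j^u$ is of SRB type. Proposition \ref{prop:final} gives Item b or c.

If both bundles are smooth, Ghys' theorem applies. A quasi-Fuchsian flow satisfies Item a by \cite[Theorem 1.1]{CP}. An Anosov diffeomorphism of $\mathbb T^2$ with smooth foliations is smoothly conjugate to a linear one \cite{Av,Gh93}, so its suspension satisfies Item c.

We turn to the converse. In Item a, and in Item b with $A=0$, the bundles are smooth. In Item b with $A\neq0$, the flow is dissipative, and by \S\ref{ssec:cubic} there is an orbit equivalence to a smooth flow that exchanges $\ell^u$ and $\ell^s$. By Proposition \ref{prop:compare}, Item a, both $j^u$ and $j^s$ must be of SRB type. Corollary \ref{cor:bv} and its symmetric version show that both bundles are $\BV$.

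In Item c we may assume that $[X,Z]=-Z$. Then $E^u=\R Z$ and $E^{wu}$ are smooth, and $\ell^u$ is the period. So $j^s+\dv X=1+Xv$ with $v$ smooth, and $\sigma^u=\alpha+dv+dw$, where $\alpha(X)=1$ and $\ker\alpha=E^u\oplus E^s$. All three terms are in $\Cs$. If $X$ is dissipative, Proposition \ref{prop:dichotomy} and Corollary \ref{cor:bv} show that $E^{ws}$ is $\BV$. If $X$ preserves a volume, then $Z$ preserves it too, because $X(\dv Z)=-\dv Z$ forces $\dv Z=0$. A volume preserving locally free action of the affine group on a closed $3$-manifold is smoothly conjugate to an algebraic one \cite{Gh85}, so both bundles are smooth. \qed

\subsection{Proof of Theorem \ref{thm:rigid}}
We apply Proposition \ref{prop:compare} with $h=j^u$, and with $h'$ the function $j^u$ of $Y$ in Item a and the function $j^s$ of $Y$ in Item b. If $h$ is of SRB type, then its coefficient $b$ is non-zero, by Proposition \ref{prop:dichotomy} and Lemma \ref{lem:riccati}. So in every case $\ell^s_X\in\{\ell^u_Y,\ell^s_Y\}$. Recall that $\ell^s_X\neq\ell^u_X$.

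In Item a it follows that $\ell^s_X=\ell^s_Y$, and the periodic data theorem applies.

In Item b it follows that $\ell^s_X=\ell^u_Y$. By Proposition \ref{prop:compare}, Item a, $j^u$ is of SRB type, so Proposition \ref{prop:final} applies. If $X$ comes from a convex projective structure, then $Y$ has the multipliers of the dual structure, and the periodic data theorem identifies it with the dual thermostat. \qed

\subsection{Proof of Corollary \ref{cor:torus}}
Consider the constant roof suspensions of the squares of the two maps. If both preserve a volume, then $\ell^s=\ell^u$ for both, so all multipliers match. Otherwise, let $X$ be a dissipative one. If its weak stable bundle is not smooth, all multipliers match by Theorem \ref{thm:rigid}. In these two cases the conjugacy is smooth by \cite{dlL}.

If $E^{ws}$ is smooth, then $d\sigma^u=a\,\iota_X\mu^+$ by Lemma \ref{lem:riccati} and Proposition \ref{prop:dichotomy}. Pairing with the closed form $dt$ gives $a=0$, so $\sigma^u$ is closed. The mapping torus has first Betti number one, and therefore $\ell^u(\gamma)=\int_\gamma\sigma^u$ is proportional to the period of $\gamma$. \qed

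\begin{Remark}
Formula \eqref{eq:curve} explains why bounded variation is the right condition. For a thermostat of degree $3$, the weak stable bundle is a smooth function of the point and of the forward endpoint of its chord, so it inherits the regularity of $\partial\Omega$. The second derivative of a convex curve is a measure, and here that measure is the transverse part of the SRB measure $\mu^-$.
\end{Remark}

\end{document}
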